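\documentclass[a4paper]{amsart}
\usepackage{amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Eis}{\mathcal E}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dR}{\mathrm{dR}}
\numberwithin{equation}{subsection}

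\begin{document}

\title[Critical values of $L$-functions of regular motives]{On critical values of $L$-functions of regular motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Deligne's conjecture, with rationality over the field of coefficients, for regular motives with rational coefficients over totally real fields, twisted by algebraic Hecke characters whose infinity type dominates the Hodge types of the motive. All non-central critical integers are covered, and no hypothesis is made on automorphy or on periods.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this article is to establish Deligne's conjecture, in the form stated in \cite{deligne}, for a class of motives defined by conditions on Hodge numbers alone. Let $K$ be a totally real field and let $M$ be a pure motive over $K$ of weight $w(M)$, with coefficients in a number field $E\subset\C$. We suppose that $M$ is \emph{regular}, meaning that its Hodge numbers are at most $1$, and \emph{polarized}, which is automatic when $E$ is totally real (see Subsection \ref{ssec:pol}). Let $L$ be a finite extension of $K$ which can be reached from a totally real extension of $K$ by a chain of cyclic extensions. Every CM extension of $K$ has this property. For an algebraic Hecke character $\chi$ of $L$ of infinity type $(n_\tau)$ and weight $w(\chi)$, put $M(\chi)=M\otimes\Res_{L/K}[\chi]$, with coefficients in $E(\chi)=E\Q(\chi)$. We say that $\chi$ \emph{dominates} $M$ if
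\[ |n_\tau-n_{\bar\tau}|>|p-q| \]
for every embedding $\tau$ of $L$ and every Hodge type $(p,q)$ of $M_{\tau|_K}\otimes_E\C$. We prove the following (see Theorem \ref{thm:regular}).

\begin{thm*}
Let $M$ be a regular polarized motive over $K$, and let $\chi$ be an algebraic Hecke character of $L$ which dominates $M$. Let $k$ be a critical integer for $M(\chi)$ with $2k\neq w(M)+w(\chi)+1$.
\begin{enumerate}[(a)]
\item If $E=\Q$, or if $w(M)$ is odd, then Deligne's conjecture holds for $M(\chi)$ at $k$:
\[ \frac{L(M(\chi),k)}{c^{+}(M(\chi)(k))}\in E(\chi)^{\times}\subset(E(\chi)\otimes\C)^{\times}. \]
\item In general it holds up to signs: there is $x\in E(\chi)^{\times}$ such that the component of this quotient at each embedding $\varphi$ of $E(\chi)$ is $\pm\varphi(x)$.
\end{enumerate}
\end{thm*}

When $w(M)+w(\chi)$ is even, no critical integer is excluded. Part (a) applies, for instance, to the motives of the Dwork family in every dimension. We also obtain its conclusion for all symmetric powers of non-CM elliptic curves over CM fields (Corollary \ref{coro:elliptic}).

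Our starting point is the theorem of Barrera Salazar and Guerberoff \cite{bsg}. They treat characters of the special form $\psi^{2}(\psi_0\circ N_{L/K})^{-1}$ on a CM quadratic extension, and integers $k$ sufficiently far to the right of the centre. They assume potential automorphy, the existence of good descents to definite unitary groups and, in odd rank, a formula for the period of $\det M$. Their conclusion holds at one embedding and up to factors in an auxiliary number field. The theorem above needs none of these assumptions and no auxiliary field.

The proof rests on the following observation. Since $\chi$ dominates $M$, the Deligne period of $N=M_L\otimes[\chi](k)$ depends only on the rank of $N$, on a CM type and on $\det N$. One therefore expects the same of $L(N,0)$, modulo the field of coefficients. We prove this for cuspidal representations of $\GL_n$ over any totally imaginary field, without self-duality (Theorem \ref{thm:ratio}). The Godement--Jacquet integral is interpreted as a cup product with an Eisenstein class on $\GL_{n^2}$. This class depends only on the central character, and it occurs with multiplicity one, so it can be compared with its Galois conjugates without being normalized. The archimedean factor is the integral of a Schur polynomial over positive hermitian matrices, and hence is not zero. Potential automorphy and Brauer induction then allow us to replace $N$ by a virtual sum of motives of Hecke characters, for which the conjecture is known. It remains to compute the period of $\det M$. We do this locally at every prime by $p$-adic Hodge theory, and conclude by the Hasse principle for squares.

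We should be clear about what is not proved. The central point is excluded, because the denominators in the Brauer factorization may vanish there. If $\chi$ does not dominate $M$, then further periods of $M$ enter, and we have no way of comparing them with automorphic periods for a general motive. Finally, the signs in (b) come from the extraction of a square root in $E\otimes\C$, and we are unable to remove them.

We close with some words on earlier work. Deligne's conjecture for Hecke characters is due to Blasius \cite{blasius} over CM fields, and to Kufner \cite{kufner} in general, building on Kings--Sprang \cite{ks}. The use of unitary groups for $M(\chi)$ goes back to Harris \cite{harris}; it was extended in \cite{guerberoff,gl,ghl}, which also treat other critical intervals in terms of automorphic periods. The potential automorphy theorem we use is that of Patrikis--Taylor \cite{pt}. The idea of comparing two representations with the same archimedean component, one of them of CM origin, is taken from Chen \cite{chen}. The Eisenstein class itself is not new: versions of it are studied in \cite{harder,bcg,ks,du}, and are applied to $\GL_n\times\GL_n$ convolutions in \cite{jls,ekrs}. For the full cohomology of a variety, the relation between the determinant and the de Rham discriminant is found in work of Ogus \cite{ogus} and Saito \cite{saito}; Proposition \ref{prop:det} is a version for direct summands.

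\subsection{Organization of the paper}
Section \ref{sec:motives} contains the two period computations (Proposition \ref{prop:det} and Lemma \ref{lemma:period}). Section \ref{sec:auto} is purely automorphic, and proves Theorem \ref{thm:ratio}. In Section \ref{sec:main} we deduce the main results, first for automorphic realizations and then for potentially automorphic ones. Section \ref{sec:further} records two further consequences.

\subsection*{Notation and conventions}
For a number field $K$ we put $J_K=\Hom(K,\C)$. Complex conjugation is denoted by $c$, and $\bar\tau=c\tau$. The letter $\sigma$ is reserved for elements of $\Aut(\C)$, and $c'$ for the elements $\sigma^{-1}c\sigma$. A \emph{CM type} of a totally imaginary field $L$ is a subset $\Phi\subset J_L$ such that $J_L=\Phi\sqcup c'\Phi$ for every $c'$.

We identify $E\otimes\C$ with $\prod_{\varphi\in J_E}\C$. An element $(x_\varphi)$ lies in $E$ if and only if $\sigma(x_\varphi)=x_{\sigma\varphi}$ for one $\varphi$ and all $\sigma$. For invertible $x$ and $y$, we write $x\sim y$ if $x/y\in E^{\times}$. This relation can be checked after enlarging $E$, which we do freely. All $L$-functions are without archimedean factors.

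\section{Motives and periods}\label{sec:motives}

A \emph{realization} $M$ over a number field $K$, with coefficients in $E$, consists of Betti realizations $M_\tau$ ($\tau\in J_K$), a de Rham realization $M_{\dR}$ and $\lambda$-adic realizations $M_\lambda$, with their usual structures and comparison isomorphisms \cite{deligne,guerberoff}. All realizations are pure. The maps $F_\infty:M_\tau\to M_{\bar\tau}$ correspond to $1\otimes c$ on the de Rham side. Given an $E$-basis of $M_\tau$ and an $E\otimes K$-basis of $M_{\dR}$, we let $\delta_\tau(M)\in(E\otimes\C)^{\times}$ be the determinant of $M_\tau\otimes\C\to M_{\dR}\otimes_{K,\tau}\C$. We write $c^{+}(M)$ for the Deligne period of $\Res_{K/\Q}M$.

\subsection{Algebraic Hecke characters}
Let $L$ be totally imaginary. A Hecke character $\chi$ of $L$ has infinity type $(n_\tau)$ if $\chi(z)=\prod_\tau\tau(z)^{-n_\tau}$ on $L_\infty^{\times}$. We use the following facts.
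\begin{enumerate}[(H1)]
\item A tuple of integers $(n_\tau)$ is an infinity type if and only if $n_\tau+n_{c'\tau}$ is independent of $\tau$ and $c'$ \cite[Chapter 0]{schappacher}.
\item In the category of absolute Hodge motives generated by abelian varieties and Artin motives, there is a motive $[\chi]$ of rank one with the $L$-function of $\chi$. It has Hodge type $(n_\tau,n_{\bar\tau})$ at $\tau$. Two objects of rank one in this category with the same $\lambda$-adic characters are isomorphic \cite[I.4.1, I.5.1]{schappacher}.
\item If $0$ is critical for $[\chi]$, then $L([\chi],0)/c^{+}([\chi])$ lies in the field of coefficients \cite{blasius,kufner}.
\end{enumerate}

\begin{lemma}\label{lemma:extend}
Let $L'/L$ be a Galois extension of totally imaginary fields. Every Hecke character of $L$ of finite order is the restriction of a Hecke character of $L'$ of finite order.
\end{lemma}
\begin{proof}
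The characters in question are those of the profinite groups $\A_{L,f}^{\times}/\overline{L^{\times}}$ and $\A_{L',f}^{\times}/\overline{L'^{\times}}$, so it suffices to see that the first injects into the second. By Chevalley's congruence subgroup theorem for units, $\overline{L'^{\times}}/L'^{\times}$ is the $\Q$-vector space $\mathcal O_{L'}^{\times}\otimes(\hat\Z/\Z)$. Its Galois invariants are $\mathcal O_L^{\times}\otimes(\hat\Z/\Z)$. Hence the Galois invariants of $\overline{L'^{\times}}$ are $\overline{L^{\times}}$.
\end{proof}

\subsection{The determinant of a polarized motive}\label{ssec:pol}
In this subsection $K$ is any number field. By a \emph{motive} over $K$ with coefficients in $E$ we mean the realization cut out in $H^{i}(Y)(j)\otimes E$, for a smooth projective variety $Y$ over $K$, by a projector induced by an algebraic correspondence with coefficients in $E$. By \cite{km}, the characteristic polynomials of Frobenius at good places are independent of $\lambda$. For each place $v$ above a prime $p$, there is a comparison isomorphism \cite{faltings}
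\begin{equation}\label{eqn:dR}
M_{\dR}\otimes_K K_v\cong(M_p\otimes_{\Q_p}B_{\dR})^{\Gal(\bar K_v/K_v)},\qquad M_p=\textstyle\bigoplus_{\lambda\mid p}M_\lambda .
\end{equation}

A motive $M$ of weight $w$ is \emph{polarized} if there is a non-degenerate, $(-1)^{w}$-symmetric morphism of realizations $M\otimes_E M\to E(-w)$ which is compatible with (\ref{eqn:dR}). If $E$ is totally real, such a pairing always exists. Indeed, an ample class on $Y$ and the Lefschetz decomposition give a pairing on $H^{i}(Y)$ which is compatible with all comparison isomorphisms and polarizes the Hodge structure. Its $E$-bilinear extension is non-degenerate on $M$, by positivity at any real embedding of $E$.

\begin{prop}\label{prop:det}
Let $M$ be a polarized motive of rank $n$ and weight $w$, and let $D=(\det M)(nw/2)$. There is $a\in K^{\times}$ such that $\Gal(\bar K/K)$ acts on every $D_\lambda$ by the character $\varepsilon$ of $K(\sqrt a)/K$. One can choose bases of $D_{\dR}$ and of the $D_\tau$ such that
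\[ \delta_\tau(D)_\varphi=\pm\sqrt{\tau(a)}\qquad(\tau\in J_K,\ \varphi\in J_E). \]
If $E=\Q$ or $w$ is odd, then the Betti and de Rham realizations of $D$, with their comparison isomorphisms, are isomorphic to those of the Artin motive $[\varepsilon]$.
\end{prop}
\begin{proof}
If $w$ is odd, then $n$ is even and the Pfaffian of the pairing trivializes $D$. Suppose that $w$ is even. The realization $D$ has rank one and carries a non-degenerate symmetric pairing with values in $E$. So the Galois action on $D_\lambda$ is by a character with values $\pm1$. By Chebotarev's theorem it is independent of $\lambda$, and this defines $a$.

Let $x_\tau$ be a basis of $D_\tau$ and $b_\tau=\langle x_\tau,x_\tau\rangle\in E^{\times}$. For every $p$, the spaces $D_\tau\otimes\Q_p$ are all isometric to $D_p$. Thus $b_\tau/b_{\tau'}$ is a square at all finite places of $E$, and therefore in $E$. After scaling, we may assume that all $b_\tau$ are equal to one element $b$.

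Let $y$ be a basis of $D_{\dR}$. For a finite place $v$ of $K$, the right-hand side of (\ref{eqn:dR}) for $D$ is free over $E\otimes K_v$ with basis $x_\tau\otimes\sqrt a$. Since (\ref{eqn:dR}) is an isometry, $\langle y,y\rangle/(b\otimes a)$ is a square in $E\otimes K_v$. This holds for all $v$, and $E\otimes K$ is a product of number fields, so it is a square in $E\otimes K$. We may thus scale $y$ so that $\langle y,y\rangle=b\otimes a^{-1}$. The relation $x_\tau=\delta_\tau(D)y$ now gives $\delta_\tau(D)^{2}=\tau(a)$.

The Artin motive $[\varepsilon]$ has periods $\sqrt{\tau(a)}$. If $E=\Q$, there is a single sign for each $\tau$, and it can be absorbed into $x_\tau$.
\end{proof}

\subsection{Deligne periods of extremal realizations}
Let $L$ be totally imaginary. A realization $N$ over $L$ is \emph{extremal} if, for some $\varphi\in J_E$, there is a CM type $\Phi_\varphi$ such that all Hodge types $(p,q)$ of $N_\tau\otimes_{E,\varphi}\C$ satisfy
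\[ p<0\leq q\qquad(\tau\in\Phi_\varphi). \]
Since the Hodge filtration is defined over $E\otimes L$, the same then holds for all embeddings, with $\Phi_{\sigma\varphi}=\sigma\Phi_\varphi$. Let $e\in E\otimes L$ be the idempotent with $(\varphi\otimes\tau)(e)=1$ exactly for $\tau\in\Phi_\varphi$. We call $e$ the \emph{type} of $N$. The integer $0$ is critical for $N$, we have $N_{\dR}/F^{0}=eN_{\dR}$, and $c^{+}(N)$ is the determinant, in $E$-bases, of
\begin{equation}\label{eqn:c+}
\Big(\bigoplus_{\tau\in J_L}N_\tau\Big)^{F_\infty=1}\otimes\C\longrightarrow eN_{\dR}\otimes\C .
\end{equation}
Restriction of scalars and base change preserve extremality.

For a realization $D$ of rank one over $L$, choose a basis of $D_{\dR}$ and bases $x_\tau$ of the $D_\tau$ with $x_{\bar\tau}=F_\infty x_\tau$, and put
\[ \Delta_e(D)=\Big(\prod_{\tau\in\Phi_\varphi}\delta_\tau(D)_\varphi\Big)_{\varphi\in J_E}. \]
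A change of Betti bases multiplies this by an element of $E^{\times}$, and a change of de Rham basis multiplies it by a norm from $e(E\otimes L)$ to $E$. So $\Delta_e(D)$ is well defined modulo $E^{\times}$. It is multiplicative for tensor products.

\begin{lemma}\label{lemma:period}
There is $\mathfrak d_e\in(E\otimes\C)^{\times}$ such that $c^{+}(N)\sim\mathfrak d_e^{\,n}\Delta_e(\det N)$ for every extremal realization $N$ of rank $n$ and type $e$.
\end{lemma}
\begin{proof}
Let $\tau_1,\dots,\tau_r$ represent the archimedean places of $L$, and let $\tau_{i,\varphi}$ be the element of $\{\tau_i,\bar\tau_i\}$ lying in $\Phi_\varphi$. Choose bases of the $N_{\tau_i}$, and transport them to $N_{\bar\tau_i}$ by $F_\infty$. The sums $x+F_\infty x$ form a basis of the source of (\ref{eqn:c+}). Let $y_1,\dots,y_n$ be a basis of $N_{\dR}$, and let $b_1,\dots,b_r$ be an $E$-basis of $e(E\otimes L)$. The $b_jy_l$ form a basis of the target. At $\varphi$, the matrix of (\ref{eqn:c+}) is the direct sum of the period matrices at the $\tau_{i,\varphi}$, followed by $B_\varphi^{-1}\otimes1_n$, where $B_\varphi=((\varphi\otimes\tau_{i,\varphi})(b_j))_{i,j}$. Take $\mathfrak d_e=(\det B_\varphi^{-1})_\varphi$.
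\end{proof}

\section{Critical values of automorphic $L$-functions}\label{sec:auto}

In this section $L$ is any totally imaginary field, $r$ is its number of archimedean places, $\A=\A_L$ and $G=\GL_n$.

\subsection{Extremal representations}
Let $\Pi$ be a regular algebraic cuspidal representation of $G(\A)$, in the sense of \cite{clozel}. Its \emph{motivic parameters} are the local Langlands parameters of $\Pi\otimes|\det|^{(1-n)/2}$, and $L(\Pi,s)$ denotes the $L$-function formed with them. At $\tau\in J_L$ the motivic parameter is $z\mapsto\bigoplus_i z^{-p_{\tau,i}}\bar z^{-q_{\tau,i}}$, with integers $p_{\tau,1}>\dots>p_{\tau,n}$. We call the pairs $(p_{\tau,i},q_{\tau,i})$ the \emph{Hodge types} of $\Pi$.

By \cite[Lemme 4.9]{clozel}, $p_{\tau,i}+q_{\tau,i}$ is a constant $w$, the weight of $\Pi$, and $\Pi_\infty$ is essentially tempered. By \cite[Th\'eor\`eme 3.13]{clozel}, the conjugate of $\Pi_f$ by $\sigma$ is the finite part of a regular algebraic cuspidal representation $\Pi^{\sigma}$, with $p_{\sigma\tau,i}(\Pi^{\sigma})=p_{\tau,i}(\Pi)$. Applying purity to all $\Pi^{\sigma}$, we get
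\begin{equation}\label{eqn:purity}
p_{\tau,i}+p_{c'\tau,n+1-i}=w\quad\text{for all }c'.
\end{equation}
At finite places, the motivic parameters of $\Pi^{\sigma}$ are the conjugates of those of $\Pi$ \cite{henniart}.

We call $\Pi$ \emph{extremal} if there is a CM type $\Phi$ with $p_{\tau,i}<0\leq q_{\tau,i}$ for all $\tau\in\Phi$ and all $i$. Then $\Pi^{\sigma}$ is extremal as well. The rest of the section is devoted to the following result.

\begin{thm}\label{thm:ratio}
Let $\Pi$ and $\Pi'$ be extremal, with the same Hodge types and the same central character, and of weight $w\neq-1$. Then $L(\Pi,0)$ and $L(\Pi',0)$ are finite and non-zero, and for all $\sigma\in\Aut(\C)$,
\[ \sigma\left(\frac{L(\Pi,0)}{L(\Pi',0)}\right)=\frac{L(\Pi^{\sigma},0)}{L(\Pi'^{\sigma},0)}. \]
\end{thm}

We begin with two reductions. The function $L(\Pi,s)$ is entire, since an extremal character is not a power of the norm. In the unitary normalization, $s=0$ becomes the point $-w/2$. So $L(\Pi,0)\neq0$ if $w\leq-2$, by \cite{js1,js2}. If $w\geq0$, we use the functional equation. It relates $L(\Pi,0)$ to the value at $0$ for a twist of $\Pi^{\vee}$ which is extremal, for $c\Phi$, of weight $-w-2$. The archimedean factors on both sides are finite at this point, and are the same for $\Pi$ and $\Pi'$. For a Weil--Deligne representation $\rho$ and a rational Haar measure, one has $\sigma\epsilon(\rho,\psi)=\epsilon(\rho^{\sigma},\sigma\psi)$, and this differs from $\epsilon(\rho^{\sigma},\psi)$ by a value of $\det\rho^{\sigma}$ at a unit depending only on $\sigma$ \cite[\S5]{deligne}. As the central characters agree, the quotient of the $\epsilon$-factors of $\Pi$ and $\Pi'$ is equivariant. Hence we may assume that $w\leq-2$. We may also assume that $n\geq2$, since otherwise $\Pi=\Pi'$.

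Let $W=\bigotimes_\tau W_\tau$, where $W_\tau$ has highest weight $(p_{\tau,i}-n+i)_i$. Then $\Pi_\infty\otimes W$ has non-zero relative Lie algebra cohomology. Put $m=n^{2}$. For an archimedean place $v$, we always write $v=\{\tau,\bar\tau\}$ with $\tau\in\Phi$. Extremality says exactly that
\begin{equation}\label{eqn:W}
W_\tau^{\vee}=S_{A_v}\otimes{\det}^{n},\qquad W_{\bar\tau}=S_{B_v},
\end{equation}
where $S_{A_v}$ and $S_{B_v}$ are the polynomial representations attached to partitions $A_v$ and $B_v$ of integers $a_v,b_v\geq0$. The central character $\omega$ of $\Pi$ satisfies
\begin{equation}\label{eqn:omega}
\omega_v(z)=z^{a_v+m}\bar z^{-b_v},\qquad|\omega|=|\cdot|^{t},\quad t=\frac{n(n-1-w)}{2}>\frac m2 .
\end{equation}

\subsection{An Eisenstein class}
Let $V=M_n(L)$ and $\mathbf G=\GL(V)\cong\GL_m$. Let $\mathbf S=\prod_v\mathbf S_v$, where $\mathbf S_v$ is the space of positive definite hermitian forms $h_v$ on $V_\tau$ modulo scalars. We represent points of $\mathbf S_v$ by forms of determinant $1$. Put
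\[ \mathbf X=\mathbf G(L)\backslash(\mathbf S\times\mathbf G(\A_f)),\qquad U=\bigotimes_v\Sym^{a_v}(V_\tau^{\vee})\otimes\det(V_\tau^{\vee})\otimes\Sym^{b_v}(V_{\bar\tau}). \]
The centre acts on $U$ by $\omega_\infty^{-1}$, so $U$ defines a local system at all sufficiently small levels. We write $H^{*}(\mathbf X,U)$ for the limit over the levels, and $H^{*}(\mathbf X,U)_\omega$ for the part on which $\A_f^{\times}$ acts by $\omega_f$. Put $q=r(m-1)$.

For $0\neq x\in V_\tau$, let $\xi=h_v(\,\cdot\,,x)/h_v(x,x)$. This is a function on $\mathbf S_v$ with values in the affine hyperplane $\{\xi\in V_\tau^{\vee}:\xi(x)=1\}$. Define
\[ \psi_v(x)=\xi^{a_v}\otimes\big(\xi\wedge(d\xi)^{m-1}\big)\otimes\bar x^{\,b_v}, \]
an $(m-1)$-form on $\mathbf S_v$ with values in the $v$-th factor of $U$. It is closed, being the pull-back of a holomorphic form of top degree on the hyperplane. It is equivariant for $\mathbf G(L_v)$, and $\psi_v(zx)=\omega_v(z)^{-1}\psi_v(x)$. For $f$ in the Schwartz space $\mathcal S=\mathcal S(V\otimes_L\A_f)$ and $\operatorname{Re}(s)\gg0$, define a $U$-valued $q$-form on $\mathbf X$ by
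\begin{equation}\label{eqn:eis}
\Eis(f,s)=|\det g|^{-s/n}\!\!\sum_{x\in(V-0)/L^{\times}}\Big(\int_{\A_f^{\times}}f(zg^{-1}x)\,\omega(z)|z|^{ns}d^{\times}z\Big)\bigwedge_v\frac{\psi_v(x)}{h_v(x,x)^{ns}},
\end{equation}
where $g\in\mathbf G(\A_f)$.

\begin{lemma}
The form $\Eis(f,s)$ extends to an entire family of forms of moderate growth, and $\Eis(f,0)$ is closed.
\end{lemma}
\begin{proof}
We can write $\psi_v(x)=h_v(x,x)^{-a_v-m}P_v(x)$, where $P_v$ is a homogeneous polynomial in $\bar x$. For a suitable Haar measure,
\[ \int_{\C^{\times}}P_v(zx)e^{-h_v(zx,zx)}\omega_v(z)|z|_v^{ns}d^{\times}z=\Gamma(a_v+m+ns)\,\frac{\psi_v(x)}{h_v(x,x)^{ns}}. \]
So the coefficients of $\Eis(f,s)$ are Mellin transforms of theta series of Schwartz functions on $V\otimes_L\A$, divided by gamma functions. These transforms are entire and of moderate growth by Poisson summation, because $\omega$ is not a power of the norm \cite[I, \S4]{js2}. Since $\psi_v(x)$ is closed, $d\Eis(f,s)=-ns\sum_v\Eis_v(f,s)$, where $\Eis_v$ is obtained by inserting $dh_v(x,x)/h_v(x,x)$ in (\ref{eqn:eis}). The same argument shows that $\Eis_v(f,s)$ is entire.
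\end{proof}

We obtain a $\mathbf G(\A_f)$-equivariant map $\Eis_\omega:\mathcal S\to H^{q}(\mathbf X,U)_\omega$, sending $f$ to the class of $\Eis(f,0)$.

\begin{lemma}\label{lemma:multone}
The space $\Hom_{\mathbf G(\A_f)}(\mathcal S,H^{q}(\mathbf X,U)_\omega)$ has dimension at most one.
\end{lemma}
\begin{proof}
No local component of $\omega$ is trivial, by (\ref{eqn:omega}). Hence the largest quotient of $\mathcal S$ with central character $\omega_f$ is the finite part $I_f$ of the normalized induction
\[ I=\omega_0\times|\det|^{1/2}_{\GL_{m-1}},\qquad\omega_0=\omega|\cdot|^{(1-m)/2}. \]
Each local factor of $I_f$ is either irreducible, or indecomposable with two distinct constituents. Thus $\End(I_f)=\C$.

Let $\mathbf X'$ be the space defined like $\mathbf X$, but dividing only by $\R_{>0}$ instead of $L_\infty^{\times}$. It is a torus bundle over $\mathbf X$, and the classes $d\log|\det|_v$ generate the cohomology of the fibres. So $H^{*}(\mathbf X,U)$ injects into $H^{*}(\mathbf X',U)$. The latter is the relative Lie algebra cohomology of the space of automorphic forms, which is a direct sum over cuspidal supports \cite{franke,fs}. By the classification theorem of \cite{js2}, the image of $I_f$ lies in the summand $\mathcal A$ with support
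\[ \omega_0,\quad|\cdot|^{(m-1)/2},\quad|\cdot|^{(m-3)/2},\quad\dots,\quad|\cdot|^{(3-m)/2}. \]
It is enough to show that $\mathcal A$ contributes exactly $I_f$ in degree $q$.

By \cite[Theorem 14]{franke}, $\mathcal A$ has a finite filtration whose graded pieces are sums of modules $\Ind_Q(\pi\otimes\Sym(\mathfrak a_Q^{*}))$. Here $\pi$ is an essentially discrete representation of the Levi factor of $Q$ with the given support, whose real exponents are non-increasing. Each $\pi$ occurs once up to permutation, and has no symmetries because the support has no repetition. By \cite{mw}, $\pi$ is a character. One of its blocks is $\omega_0$, and the others come from cutting the segment $(m-1)/2,\dots,(3-m)/2$ into subsegments.

By \cite[III.3.3]{bw}, such a module has no cohomology in degrees less than the length $\ell$ of the corresponding Kostant representative, and contributes $\Ind_Q(\pi_f)$ in degree $\ell$. The length is computed as follows. Write the archimedean components of the support as $\prod_\tau\tau(z)^{e_\tau}$. Then $\ell$ is the number of triples consisting of an embedding $\tau$ and two entries in different blocks, of which the earlier has the larger $e_\tau$. By (\ref{eqn:omega}), the exponent of $\omega_0$ is larger than all the others for $\tau\in\Phi$, and smaller than all the others for $\tau\notin\Phi$. Wherever $\omega_0$ is placed, it therefore contributes $r(m-1)=q$ to $\ell$. If there are at least two subsegments, then they are in decreasing order, and $\ell\geq q+2r$. If there is only one, then $\ell=q$, and $\omega_0$ comes first because $t>m/2$. So $\Ind_Q(\pi_f)=I_f$, and the long exact sequences of the filtration finish the proof.
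\end{proof}

\subsection{The archimedean integral}
Let $\iota:G\times G\to\mathbf G$ be given by $\iota(g_1,g_2)x=g_1xg_2^{-1}$. Let $S$ be the product over $v$ of the spaces of positive definite hermitian $n\times n$ matrices $y=gg^{*}$ modulo scalars. It has dimension $q$, and $\iota$ induces a map $S\times S\to\mathbf S$. Identify $V^{\vee}$ with $V$ by the trace form, and trivialize $\det V^{\vee}$ by the standard basis. By (\ref{eqn:W}), the formula
\[ \xi^{a_v}\otimes1\otimes\bar x^{\,b_v}\longmapsto{}^{t}S_{A_v}(\xi)\otimes S_{B_v}(\bar x) \]
defines a linear map $\kappa:U\to\End(W)$ with $\kappa(\iota(g_1,g_2)u)=g_1\kappa(u)g_2^{-1}$. Put
\[ \Psi=\kappa\,\iota^{*}\bigwedge_v\psi_v(1). \]
This is a closed $q$-form on $S\times S$, invariant under the diagonal action of $G(L_\infty)$. In its definition, the function $\xi$ at the place $v$ is
\begin{equation}\label{eqn:xi}
\xi_v=y_2y_1^{-1}/\tr(y_2y_1^{-1}).
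\end{equation}

Let $C^{\bullet}$ be the complex of $G(L_\infty)$-invariant forms on $S$ with values in $\Pi_\infty\otimes W$, where we take smooth vectors in $\Pi_\infty$. It is finite-dimensional, and is the relative Lie algebra complex. For $u\in C^{\bullet}$, put
\[ Tu=\mathrm{pr}_{1*}(\Psi\wedge\mathrm{pr}_2^{*}u), \]
where $\mathrm{pr}_{1*}$ is integration along the fibres. Up to non-zero constants, the matrix entries of $T$ are Godement--Jacquet integrals of $\Pi_\infty$, at the point $-w/2\geq1$ in the unitary normalization. They converge absolutely, because $\Pi_\infty$ is essentially tempered.

\begin{lemma}\label{lemma:arch}
There is a constant $\gamma\neq0$, depending only on $W$, such that $Tu-\gamma u$ is a coboundary for every cocycle $u\in C^{\bullet}$.
\end{lemma}
\begin{proof}
The eigenvalues of the matrix (\ref{eqn:xi}) are positive with sum $1$. So the function $\rho=\prod_v\det\xi_v$ is invariant, and satisfies $0<\rho\leq e^{-\epsilon\,\mathrm{dist}(y_1,y_2)}$ for some $\epsilon>0$. For $z\in\C$, the form $\Psi_z=\rho^{z}\Psi$ is again closed, since locally it is the pull-back of a holomorphic form of top degree. Let $T_z$ be the operator with kernel $\Psi_z$. It is holomorphic for $\operatorname{Re}(z)>0$ and continuous for $\operatorname{Re}(z)\geq0$.

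Over $y_1=1$, the function $\xi_v$ identifies the $v$-th factor of the fibre with the bounded set $\Omega$ of positive definite hermitian matrices of trace $1$. On $\Omega$, the form $\xi\wedge(d\xi)^{m-1}$ is a non-zero constant multiple of Lebesgue measure. Therefore
\[ \gamma(z):=\mathrm{pr}_{1*}\Psi_z=\mathrm{const}\cdot\bigotimes_v\Big(\int_\Omega(\det\xi)^{z}\ {}^{t}S_{A_v}(\xi)\,d\xi\Big)\otimes1 . \]
Each integral commutes with the unitary group, so it is a scalar. At $z=0$ its trace is the integral of a Schur polynomial in positive variables. Hence $\gamma=\gamma(0)\neq0$.

Let $u$ be a cocycle. The geodesic homotopy between $\mathrm{pr}_1$ and $\mathrm{pr}_2$ is equivariant, and gives an invariant form $Hu$ on $S\times S$ with $\mathrm{pr}_2^{*}u-\mathrm{pr}_1^{*}u=dHu$. For $y_1$ in a compact set, the forms $Hu$ and $\Psi$ and their first derivatives grow at most exponentially in $\mathrm{dist}(y_1,y_2)$. For $\operatorname{Re}(z)\gg0$ we may thus apply Stokes' theorem along the fibres, which gives
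\[ T_zu-\gamma(z)u=\pm\,d\,\mathrm{pr}_{1*}(\Psi_z\wedge Hu). \]
So the image of $T_zu-\gamma(z)u$ in the finite-dimensional space $C^{\bullet}/dC^{\bullet}$ vanishes for $\operatorname{Re}(z)\gg0$. By analytic continuation it vanishes at $z=0$.
\end{proof}

\subsection{The main formula for critical values}
Fix a sufficiently small compact open subgroup $K_f=\prod K_{\mathfrak p}$ of $G(\A_f)$ with $\Pi_f^{K_f}\neq0$. Let $\Sigma$ be a finite set of primes outside which $K_{\mathfrak p}=G(\mathcal O_{\mathfrak p})$, and let $f_0\in\mathcal S$ be the characteristic function of $\prod_{\mathfrak p\in\Sigma}K_{\mathfrak p}\times\prod_{\mathfrak p\notin\Sigma}M_n(\mathcal O_{\mathfrak p})$. The space $X=G(L)\backslash(S\times G(\A_f)/K_f)$ is an oriented manifold of dimension $q$. Since $f_0$ is bi-invariant under $K_f$, we have a class $\kappa\iota^{*}\Eis_\omega(f_0)$ of degree $q$ on $X\times X$.

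Cusp forms define compactly supported classes, whose cup products with classes of moderate growth are computed by integration \cite{borel}. By \cite{franke,js2} and Poincar\'e duality, the generalized Hecke eigenspace $H_c^{*}(X,W)[\Pi]$ consists of the classes coming from $\Pi$. Fix a degree $i$ in which it is not zero. For $u\in H_c^{i}(X,W)[\Pi]$ and $u'\in H_c^{q-i}(X,W^{\vee})[\Pi^{\vee}]$, put
\[ (u',u)=\int_X u'\cup u,\qquad Z(u',u)=\int_{X\times X}\mathrm{pr}_1^{*}u'\cup\kappa\iota^{*}\Eis_\omega(f_0)\cup\mathrm{pr}_2^{*}u . \]
The first pairing is perfect.

\begin{prop}\label{prop:formula}
There is a constant $C\neq0$, depending only on $W$, $K_f$ and $i$, such that $Z(u',u)=C\,L^{\Sigma}(\Pi,0)\,(u',u)$.
\end{prop}
\begin{proof}
Represent $u$ and $u'$ by cuspidal differential forms, and replace $\Eis(f_0,0)$ by $\Eis(f_0,s)$ in the integral. The result is entire in $s$. For $\operatorname{Re}(s)\gg0$ it is the integral of Godement and Jacquet \cite[\S\S12--13]{gj}, and it unfolds as follows. The singular matrices $x$ in (\ref{eqn:eis}) contribute zero, by cuspidality. The invertible ones form a single orbit of the second factor, and we may take $x=1$. The integral over $g_2$ then extends over all of $G(\A)$ modulo the centre, and is a product of local operators on $\Pi$. Note that $|\det\iota(g_1,g_2)|^{-s/n}=|\det(g_1^{-1}g_2)|^{s}$. The finite part of the operator is therefore
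\[ \int_{G(\A_f)}f_0(g)\,\Pi_f(g)\,|\det g|^{s}dg , \]
which acts on $\Pi_f^{K_f}$ by $\mathrm{vol}(K_f)L^{\Sigma}(\Pi,s)$. The archimedean part has kernel $\Psi\prod_vh_v(1,1)^{-ns}$. It converges absolutely for $\operatorname{Re}(s)>w/2$, and equals $T$ at $s=0$. Continuing to $s=0$, we find that $Z(u',u)$ is $L^{\Sigma}(\Pi,0)(u',Tu)$ times a non-zero constant coming from the measures and orientations. Lemma \ref{lemma:arch} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ratio}]
Choose $K_f$, $\Sigma$ and $i$ to serve for both $\Pi$ and $\Pi'$. An automorphism $\sigma$ induces $\sigma$-linear isomorphisms from the Betti cohomology with coefficients in $W$ and $U$ to that with coefficients in $W^{\sigma}$ and $U^{\sigma}$. They commute with the Hecke action, pull-backs, cup products and integration. Moreover $W^{\sigma}$, $U^{\sigma}$, $\kappa^{\sigma}$ and $\omega^{\sigma}$ are the data attached to $\Pi^{\sigma}$.

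Since $w\leq-2$, the Euler factors at $\Sigma$ are finite at $s=0$. By Proposition \ref{prop:formula} for $\Pi^{\sigma}$, the map $\Eis_{\omega^{\sigma}}$ is then not zero. Lemma \ref{lemma:multone} gives a constant $c_\sigma$, depending only on $\omega$ and $\sigma$, with
\[ \sigma\circ\Eis_\omega\circ\sigma^{-1}=c_\sigma\,\Eis_{\omega^{\sigma}} . \]
As $f_0$ has rational values, $\sigma Z(u',u)=c_\sigma Z(\sigma u',\sigma u)$. Also $\sigma(u',u)=(\sigma u',\sigma u)$. Choose $u$ and $u'$ with $(u',u)\neq0$, and let $C$ and $C_\sigma$ be the constants of Proposition \ref{prop:formula} for $W$ and $W^{\sigma}$. We obtain
\[ \frac{\sigma L^{\Sigma}(\Pi,0)}{L^{\Sigma}(\Pi^{\sigma},0)}=\frac{c_\sigma C_\sigma}{\sigma(C)} . \]
The Euler factors at $\Sigma$ are equivariant, so we may drop the superscript $\Sigma$. The right-hand side is the same for $\Pi$ and $\Pi'$, which proves the theorem.
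\end{proof}

\section{The main theorems}\label{sec:main}

\subsection{Automorphic realizations}
\begin{dfn}\label{dfn:auto}
A realization $M$ over a number field $K$, with coefficients in $E\subset\C$, is \emph{automorphic} if its $\lambda$-adic realizations are strictly compatible, and there are regular algebraic cuspidal representations $\Pi_1,\dots,\Pi_l$ of general linear groups over $K$ with the following property. At every finite place, the Frobenius-semisimple Weil--Deligne representation of $M$ is the sum of the motivic parameters of the $\Pi_j$, and at every embedding the Hodge types of $M$ are those of the $\Pi_j$ taken together.

We call $M$ \emph{potentially automorphic} if there is a finite Galois extension $K'/K$ such that $M_{K''}$ is automorphic for every intermediate field $K''$ with $K'/K''$ solvable.
\end{dfn}

If $M$ is automorphic, then the component of $L(M,s)$ at $\sigma|_E$ is $\prod_jL(\Pi_j^{\sigma},s)$. Automorphy is preserved by twisting with algebraic Hecke characters, and by cyclic base change \cite[Chapter 3]{ac}.

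We use the following theorem of Patrikis and Taylor \cite[Theorem 2.1]{pt}. A pure, regular, totally odd polarized weakly compatible system over a totally real field is a direct sum of weakly compatible systems, which become automorphic and cuspidal over a common finite Galois extension. Descent to the fields $K''$ and strict compatibility are obtained in the proof of \cite[Corollary 2.2]{pt}, using local-global compatibility \cite{caraiani}. The $\lambda$-adic realizations of a regular polarized motive form such a system. It is totally odd because the pairing has sign $(-1)^{w}$, and complex conjugations act on $E(-w)$ by the same sign. Thus \emph{every regular polarized motive over a totally real field is potentially automorphic}.

\subsection{Deligne's conjecture: the automorphic case}
\begin{prop}\label{prop:auto}
Let $N$ be an automorphic extremal realization over $L$, of weight $w\neq-1$. After enlarging $E$, there is a direct sum $N'$ of motives of the form $\Res_{L'/L}[\mu]$ such that
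\begin{enumerate}[(i)]
\item $N'$ is extremal, with the same rank and type as $N$, and $\det N'_\lambda\cong\det N_\lambda$;
\item $L(N,0)\sim c^{+}(N')$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\Pi$ be one of the representations attached to $N$. It is extremal, say on $\GL_n$ and for the CM type $\Phi$. Choose a totally real cyclic extension $F/\Q$ of degree $n$, linearly disjoint from $L$, and let $L'=LF$. Numbering the embeddings of $F$, we identify $J_{L'}$ with $J_L\times\{1,\dots,n\}$. Put
\[ n_{(\tau,i)}=p_{\tau,i}\quad(\tau\in\Phi),\qquad n_{(\tau,i)}=p_{\tau,n+1-i}\quad(\tau\notin\Phi). \]
Each $c'$ acts trivially on $J_F$. By (\ref{eqn:purity}) and (H1), this is the infinity type of a Hecke character $\mu$ of $L'$. Its conjugates under $\Gal(L'/L)$ are distinct. Automorphic induction \cite{ac,henniartai} gives a regular algebraic cuspidal representation $\Pi'$ whose motivic parameters are those of $\Res_{L'/L}[\mu]$. It has the same Hodge types as $\Pi$, so the two central characters differ by a character of finite order. Multiplying $\mu$ by a character $\nu$ multiplies the central character of $\Pi'$ by $\nu|_{\A_L^{\times}}$. By Lemma \ref{lemma:extend}, we may thus assume that the central characters agree.

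Let $N'$ be the sum of these motives $\Res_{L'/L}[\mu]$, one for each $\Pi$. Then (i) holds by construction. Theorem \ref{thm:ratio} gives $L(N,0)\sim L(N',0)$, and (H3) gives $L(N',0)\sim c^{+}(N')$.
\end{proof}

\subsection{Deligne's conjecture: the potentially automorphic case}
The next theorem requires no polarization. It says that the only possible obstruction to Deligne's conjecture is the period of the determinant.

\begin{thm}\label{thm:pot}
Let $M$ be a potentially automorphic realization over a number field $K$, and let $L$ be obtained from $K$ by a chain of cyclic extensions. Let $\chi$ be an algebraic Hecke character of $L$ which dominates $M$, and let $k$ be a critical integer for $M(\chi)$ with $2k\neq w(M)+w(\chi)+1$. Put $N=M_L\otimes[\chi](k)$. Then $N$ is extremal, say of type $e$, and $\det N_\lambda$ is given by an algebraic Hecke character $\eta$. The function $L(M(\chi),s)$ is holomorphic and non-zero at $k$, and
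\[ \frac{L(M(\chi),k)}{c^{+}(M(\chi)(k))}\sim\frac{\Delta_e([\eta])}{\Delta_e(\det N)} . \]
\end{thm}
\begin{proof}
Since $M(\chi)(k)=\Res_{L/K}N$, the left-hand side is $L(N,0)/c^{+}(N)$. Domination implies that $n_\tau\neq n_{\bar\tau}$ for all $\tau$. So $L$ is totally imaginary, and $\Phi=\{\tau:n_\tau<n_{\bar\tau}\}$ is a CM type by (H1). It also implies that the Hodge types $(p,q)$ of $N$ at $\tau\in\Phi$ satisfy $p<q$. Criticality then means that $p<0\leq q$. Hence $N$ is extremal, and its weight is not $-1$.

Let $K'$ be as in Definition \ref{dfn:auto}, and regard $\Gamma=\Gal(LK'/L)$ as a subgroup of $\Gal(K'/K)$. By the Brauer--Solomon theorem \cite[15.10]{cr}, there are solvable subgroups $\Gamma_j\subset\Gamma$ and integers $m_j$ with
\begin{equation}\label{eqn:brauer}
1=\sum_jm_j\Ind_{\Gamma_j}^{\Gamma}1 .
\end{equation}
Let $K_j\subset K'$ and $L_j\subset LK'$ be the fixed fields of $\Gamma_j$. Then $M_{K_j}$ is automorphic, and $L_j=LK_j$ is obtained from $K_j$ by a chain of cyclic extensions. So $N_{L_j}$ is automorphic. Let $N_j'$ be attached to it by Proposition \ref{prop:auto}, and put $R_j=\Res_{L_j/L}N_j'$, which is extremal of type $e$. From (\ref{eqn:brauer}) we get $L(N,s)=\prod_jL(N_{L_j},s)^{m_j}$. All factors are holomorphic and non-zero at $0$, and
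\begin{equation}\label{eqn:product}
L(N,0)\sim\prod_jc^{+}(R_j)^{m_j}.
\end{equation}

The rank and determinant of an induced representation depend only on those of the representation being induced. So $R_j$ has the same rank and the same $\lambda$-adic determinant as $\Res_{L_j/L}N_{L_j}$. By (\ref{eqn:brauer}), $\sum_jm_j\operatorname{rk}R_j$ is the rank $n$ of $N$, and the rank one motive $\bigotimes_j(\det R_j)^{\otimes m_j}$ has $\lambda$-adic realizations $\det N_\lambda$. This shows that $\eta$ exists, and by (H2) this motive is isomorphic to $[\eta]$. Applying Lemma \ref{lemma:period} to the $R_j$ in (\ref{eqn:product}), and then to $N$, we find
\[ L(N,0)\sim\mathfrak d_e^{\,n}\Delta_e([\eta]),\qquad c^{+}(N)\sim\mathfrak d_e^{\,n}\Delta_e(\det N).\qedhere \]
\end{proof}

Note that the summands produced by potential automorphy are never assumed to come from summands of $M$. We can now prove the result announced in the introduction.

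\begin{thm}\label{thm:regular}
Let $M$, $L$, $\chi$ and $k$ be as in Theorem \ref{thm:pot}, and suppose that $M$ is a polarized motive. Then there is $x\in E(\chi)^{\times}$ such that
\[ L(M(\chi),k)_\varphi=\pm\,\varphi(x)\,c^{+}(M(\chi)(k))_\varphi\qquad(\varphi\in J_{E(\chi)}). \]
If $E=\Q$ or $w(M)$ is odd, all the signs can be taken to be $+$. In particular, this holds for every regular polarized motive over a totally real field $K$, and every $L$ obtained from a totally real extension of $K$ by a chain of cyclic extensions.
\end{thm}
\begin{proof}
Let $n$ be the rank of $M$, and let $D$ and $\varepsilon$ be as in Proposition \ref{prop:det}. Put $D'=[\chi]^{\otimes n}(nk-nw(M)/2)$. Then $\det N=D_L\otimes D'$, and $[\eta]\cong[\varepsilon]_L\otimes D'$ by (H2). The right-hand side in Theorem \ref{thm:pot} is therefore $\Delta_e([\varepsilon]_L)/\Delta_e(D_L)$. By Proposition \ref{prop:det}, it is represented by an element all of whose components are $\pm1$, and by $1$ if $E=\Q$ or $w(M)$ is odd.

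For the last assertion, replace $K$ by the given totally real extension. This changes neither side of the formula, and $M$ remains regular and polarized. It is thus potentially automorphic.
\end{proof}

\section{Remarks about other motives}\label{sec:further}

\subsection{Elliptic curves and Artin twists}
Since Section \ref{sec:auto} makes no use of unitary groups, the method also applies to motives over CM fields which are not conjugate self-dual.

\begin{coro}\label{coro:elliptic}
Let $A$ be an elliptic curve without complex multiplication over a CM field $L$, let $j\geq0$, and let $\chi$ be an algebraic Hecke character of $L$ with $|n_\tau-n_{\bar\tau}|>j$ for all $\tau$. Then Deligne's conjecture holds for $\Sym^{j}H^{1}(A)\otimes[\chi]$ at every non-central critical integer.
\end{coro}
\begin{proof}
The motive $\Sym^{j}H^{1}(A)$ has rational coefficients. It is potentially automorphic by \cite[\S7.1]{acc}, where descent to the intermediate fields is also carried out; compatibility at all finite places follows from \cite{varma} and the purity of the Weil--Deligne representations of $A$. Apply Theorem \ref{thm:regular} with $K=L$.
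\end{proof}

Brauer induction yields motives with arbitrarily large Hodge numbers.

\begin{coro}
Let $M$ be a regular polarized motive over a totally real field $K$, with $E=\Q$ or $w(M)$ odd. Let $L'/L$ be a Galois extension of CM fields containing $K$, let $\rho$ be a representation of $\Gal(L'/L)$, and let $\chi$ be an algebraic Hecke character of $L$ which dominates $M$. Then Deligne's conjecture holds for $M_L\otimes[\rho]\otimes[\chi]$ at every non-central critical integer.
\end{coro}
\begin{proof}
Write $\rho$ as an integral combination of representations induced from characters $\nu_j$ of intermediate fields $L_j$, which are CM fields. Theorem \ref{thm:regular} applies to $M$ and each character $\nu_j\cdot(\chi\circ N_{L_j/L})$. The $L$-values involved are non-zero, and both $L$-values and Deligne periods are multiplicative in direct sums.
\end{proof}

\begin{rem}
Without a polarization, Theorem \ref{thm:pot} shows that Deligne's conjecture for $M(\chi)$ at $k$ is equivalent to the relation $\Delta_e(\det N)\sim\Delta_e([\eta])$. This is a case of his conjecture that every motive of rank one comes from a Hecke character \cite[8.1]{deligne}, which remains open.
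\end{rem}

\begin{thebibliography}{99}

\bibitem{acc} P. Allen, F. Calegari, A. Caraiani, T. Gee, D. Helm, B. Le Hung, J. Newton, P. Scholze, R. Taylor and J. Thorne, \emph{Potential automorphy over CM fields}, Ann. of Math. \textbf{197} (2023).
\bibitem{ac} J. Arthur and L. Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Studies 120, 1989.
\bibitem{bsg} D. Barrera Salazar and L. Guerberoff, \emph{On critical values of $L$-functions of potentially automorphic motives}, arXiv preprint, 2016.
\bibitem{bcg} N. Bergeron, P. Charollois and L. Garc\'ia, \emph{Eisenstein cohomology classes for $\GL_N$ over imaginary quadratic fields}, J. Reine Angew. Math. \textbf{797} (2023).
\bibitem{blasius} D. Blasius, \emph{On the critical values of Hecke $L$-series}, Ann. of Math. \textbf{124} (1986).
\bibitem{borel} A. Borel, \emph{Stable real cohomology of arithmetic groups II}, in Manifolds and Lie groups, Progr. Math. 14, 1981.
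\bibitem{bw} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.
\bibitem{caraiani} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. \textbf{161} (2012).
\bibitem{chen} S.-Y. Chen, \emph{Algebraicity of ratios of Rankin--Selberg $L$-functions and its application to Deligne's conjecture for symmetric power $L$-functions}, arXiv preprint, 2022.
\bibitem{clozel} L. Clozel, \emph{Motifs et formes automorphes: applications du principe de fonctorialit\'e}, in Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.
\bibitem{cr} C. Curtis and I. Reiner, \emph{Methods of representation theory I}, Wiley, 1981.
\bibitem{deligne} P. Deligne, \emph{Valeurs de fonctions $L$ et p\'eriodes d'int\'egrales}, Proc. Sympos. Pure Math. \textbf{33}, part 2, 1979.
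\bibitem{du} Z. Du, \emph{Algebraic Eisenstein classes for $\GL_n$ with applications to the Bianchi case}, arXiv:2610.08375.
\bibitem{ekrs} \emph{Eisenstein--Kronecker classes and $p$-adic Rankin--Selberg $L$-functions}, arXiv:2612.50575.
\bibitem{faltings} G. Faltings, \emph{Crystalline cohomology and $p$-adic Galois representations}, in Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989.
\bibitem{franke} J. Franke, \emph{Harmonic analysis in weighted $L_2$-spaces}, Ann. Sci. \'Ecole Norm. Sup. \textbf{31} (1998).
\bibitem{fs} J. Franke and J. Schwermer, \emph{A decomposition of spaces of automorphic forms, and the Eisenstein cohomology of arithmetic groups}, Math. Ann. \textbf{311} (1998).
\bibitem{gj} R. Godement and H. Jacquet, \emph{Zeta functions of simple algebras}, Lecture Notes in Math. 260, 1972.
\bibitem{ghl} H. Grobner, M. Harris and J. Lin, \emph{Deligne's conjecture for automorphic motives over CM-fields}, arXiv preprint, 2018.
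\bibitem{guerberoff} L. Guerberoff, \emph{Period relations for automorphic forms on unitary groups and critical values of $L$-functions}, Doc. Math. \textbf{21} (2016).
\bibitem{gl} L. Guerberoff and J. Lin, \emph{Galois equivariance of critical values of $L$-functions for unitary groups}, arXiv preprint, 2016.
\bibitem{harder} G. Harder, \emph{Some results on the Eisenstein cohomology of arithmetic subgroups of $\GL_n$}, in Lecture Notes in Math. 1447, 1990.
\bibitem{harris} M. Harris, \emph{$L$-functions and periods of polarized regular motives}, J. Reine Angew. Math. \textbf{483} (1997).
\bibitem{henniart} G. Henniart, \emph{Sur la conjecture de Langlands locale pour $\GL_n$}, J. Th\'eor. Nombres Bordeaux \textbf{13} (2001).
\bibitem{henniartai} G. Henniart, \emph{Induction automorphe globale pour les corps de nombres}, Bull. Soc. Math. France \textbf{140} (2012).
\bibitem{js1} H. Jacquet and J. Shalika, \emph{A non-vanishing theorem for zeta functions of $\GL_n$}, Invent. Math. \textbf{38} (1976).
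\bibitem{js2} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic representations I, II}, Amer. J. Math. \textbf{103} (1981).
\bibitem{jls} Y. Jin, D. Liu and B. Sun, \emph{Period relations for Rankin--Selberg convolutions for $\GL(n)\times\GL(n)$}, arXiv preprint, 2024.
\bibitem{km} N. Katz and W. Messing, \emph{Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. \textbf{23} (1974).
\bibitem{ks} G. Kings and J. Sprang, \emph{Eisenstein--Kronecker classes, integrality of critical values of Hecke $L$-functions and $p$-adic interpolation}, Ann. of Math. \textbf{202} (2025).
\bibitem{kufner} H.-U. Kufner, \emph{Deligne's conjecture on the critical values of Hecke $L$-functions}, arXiv preprint, 2024.
\bibitem{mw} C. M\oe glin and J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{22} (1989).
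\bibitem{ogus} A. Ogus, \emph{Hodge cycles and crystalline cohomology}, in Lecture Notes in Math. 900, 1982.
\bibitem{pt} S. Patrikis and R. Taylor, \emph{Automorphy and irreducibility of some $l$-adic representations}, Compos. Math. \textbf{151} (2015).
\bibitem{saito} T. Saito, \emph{Jacobi sum Hecke characters, de Rham discriminant, and the determinant of $\ell$-adic cohomologies}, J. Algebraic Geom. \textbf{3} (1994).
\bibitem{schappacher} N. Schappacher, \emph{Periods of Hecke characters}, Lecture Notes in Math. 1301, 1988.
\bibitem{varma} I. Varma, \emph{Local-global compatibility for regular algebraic cuspidal automorphic representations when $\ell\neq p$}, Forum Math. Sigma \textbf{12} (2024).

\end{thebibliography}

\end{document}
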